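\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vp}{{\varphi}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\begin{document}

\title[The lower density of harmonic measure]{The lower density of harmonic measure in domains with thick complements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harmonic measure, lower density, rectifiability, packing measure}
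\subjclass[2020]{31B05, 31A15, 28A75, 28A78}

\begin{abstract}
We prove a version of Bishop's lower density conjecture in all dimensions. If the complement of a domain $\Omega\subset\R^{n+1}$ is uniformly thick in some dimension $s>n$, then harmonic measure is $n$-rectifiable on the set where its lower $n$-density is positive and finite. For $s=n$ the same holds under a separation condition satisfied by all simply connected planar domains, and it fails in general.
\end{abstract}

\maketitle

\section{Introduction}

Much of the geometry of a domain $\Omega\subset\R^{n+1}$ is recorded by the lower and upper densities of its harmonic measure $\omega$,
\[
\Theta_*(x)=\liminf_{r\to0}\frac{\omega(B(x,r))}{r^n},\qquad
\Theta^*(x)=\limsup_{r\to0}\frac{\omega(B(x,r))}{r^n}.
\]
Let us call a measure {\it $n$-rectifiable} if it is absolutely continuous with respect to the Hausdorff measure $\HH^n$ and vanishes outside a countable union of rotated $n$-dimensional Lipschitz graphs. For simply connected planar domains both densities are well understood. By the work of McMillan, Makarov and Pommerenke (see \cite[Chapter VI]{GM}), $\omega$ is $1$-rectifiable on the set of cone points, and $\Theta^*=\infty$ at $\omega$-almost every other point. The {\it lower density conjecture} of Bishop \cite{Bi} asserted that $\Theta_*=0$ at almost all of these other points. It was proved by Choi \cite{Ch}.

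Neither statement is literally true in higher dimensions. Wolff \cite{Wo} built snowflakes in $\R^3$ where $\Theta^*=0$ almost everywhere, and others where $\Theta_*=\infty$ almost everywhere. What may survive is a zero--infinity law: away from the rectifiable part of $\omega$, each density should take only the values $0$ and $\infty$. For the upper density, this law is equivalent to the next result. Azzam, Mourgoglou and Tolsa \cite{AMT} proved it for porous boundaries, and porosity was removed in \cite{AHM}.

\begin{theoremA}
Let $n\geq1$, let $\Omega\subsetneq\R^{n+1}$ be a domain, and let $E\subset\partial\Omega$ satisfy $\HH^n(E)<\infty$. If $\omega|_E\ll\HH^n$, then $\omega|_E$ is $n$-rectifiable.
\end{theoremA}

The law for the lower density does not follow from this. A set on which $0<\Theta_*<\infty$ has $\sigma$-finite packing measure, but its Hausdorff measure may be zero, and then Theorem A says nothing. Besides Choi's theorem, the closest results we know are the following. Badger \cite{Ba} showed that in an NTA domain $\omega$ is rectifiable on the set where {\it surface measure} has finite lower density. Kenig, Preiss and Toro \cite{KPT} extended part of the planar theory to the two-phase setting. Lloret and Tolsa \cite{LT} recently studied the oscillation of the density ratios at points where the density vanishes.

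In this paper we settle the question for the lower density in terms of the size of the complement. Write $K=\R^{n+1}\setminus\Omega$ and $\delta(z)=\dist(z,K)$. We say that $K$ is {\it $s$-thick} if there are $c_0,r_0>0$ such that
\[
\HH^s_\infty(K\cap B(x,r))\geq c_0\,r^s\qquad\text{for all $x\in K$ and $0<r\leq r_0$.}
\]
We say that $\Omega$ has the {\it separation property} if there is $C_0\geq1$ such that any $z,z'\in\Omega$ are joined by a path $\gamma\subset\Omega$ for which
\begin{equation}\label{eqsep}
\diam\gamma\leq C_0\diam\gamma'\quad\text{and}\quad
\gamma'\cap B(w,C_0\delta(w))\neq\varnothing\ \text{ for all $w\in\gamma$,}
\end{equation}
whenever $\gamma'\subset\Omega$ is a path from $z$ to $z'$. These are the Gehring--Hayman condition (for diameters) and the ball separation condition from the theory of Gromov hyperbolic domains \cite{BHK}. They hold in uniform domains, by the definition of a uniform curve. They also hold in every simply connected planar domain, with $\gamma$ the hyperbolic geodesic \cite[Chapter 4]{Po}.

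\begin{theorem}\label{teo1}
Let $n\geq1$ and let $\Omega\subsetneq\R^{n+1}$ be a domain with harmonic measure $\omega$. Assume that either
\begin{enumerate}[{\rm(a)}]
\item $\R^{n+1}\setminus\Omega$ is $s$-thick for some $s>n$, or
\item $\R^{n+1}\setminus\Omega$ is $n$-thick and $\Omega$ has the separation property.
\end{enumerate}
Then the restriction of $\omega$ to $\{x:0<\Theta_*(x)<\infty\}$ is $n$-rectifiable.
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item In (a) there is no quantitative connectivity assumption. Every domain with exterior corkscrews qualifies, with $s=n+1$.
\item In neither case does $\omega$ have to be doubling, or $\partial\Omega$ have $\sigma$-finite $\HH^n$-measure. Absolute continuity is part of the conclusion.
\item Simply connected planar domains satisfy (b). For them we obtain a proof, without conformal mappings beyond \eqref{eqsep}, of the part of Choi's theorem that can hold in higher dimensions. We do not reprove the other part, that $\Theta_*<\infty$ almost everywhere, which is false in space.
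\end{enumerate}

Together with Theorem A, this gives the full list of possible behaviors.

\begin{corollary}\label{coro1}
Let $\Omega$ be as in Theorem \ref{teo1} and let $R=\{0<\Theta_*=\Theta^*<\infty\}$. Then $\omega|_R$ is $n$-rectifiable, and at $\omega$-almost every point outside $R$ the pair $(\Theta_*,\Theta^*)$ equals $(0,0)$, $(0,\infty)$ or $(\infty,\infty)$.
\end{corollary}

All three pairs occur, as the snowflakes of Wolff and von Koch show. We also get a version of Theorem A for the packing measure $\PP^n$.

\begin{corollary}\label{coro2}
Let $\Omega$ be as in Theorem \ref{teo1} and let $E\subset\partial\Omega$ be a Borel set with $\PP^n(E)<\infty$. If $\omega|_E\ll\PP^n$, then $\omega|_E$ is $n$-rectifiable.
\end{corollary}

Since Theorem A holds in every domain, one might expect that the assumptions of Theorem \ref{teo1} can be removed too. They cannot. In (a) one cannot take $s=n$, and in (b) one cannot drop the separation property.

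\begin{theorem}\label{teo2}
For every $n\geq1$ there are a domain $\Omega\subset\R^{n+1}$ with $n$-thick complement and a closed set $E\subset\partial\Omega$ such that
\[
\omega(E)>0=\HH^n(E),\qquad 0<\Theta_*<\infty\quad\text{$\omega$-a.e.\ on $E$,}
\]
and $\omega(E\cap\Gamma)=0$ for every $n$-dimensional Lipschitz graph $\Gamma$. When $n=1$, the measure $\omega|_E$ is comparable to $\PP^1|_E$.
\end{theorem}

\section{Some notation}

The notation $a\lesssim b$ means $a\leq Cb$, and a subscript indicates an additional parameter on which $C$ depends. Balls are open unless they carry a bar, and $tB$ is the ball concentric with $B$ with $t$ times its radius $r(B)$. The Hausdorff content is $\HH^s_\infty$. If $v$ is subharmonic, $\Delta v$ denotes its Riesz measure. The Green function of an open set $V$ is $G_V$, normalized by $-\Delta G_V(p,\cdot)=\delta_p$ in $V$ and extended by zero.

We will use the density theorems \cite[Proposition 2.2]{Fa}. For a Borel set $Y$ and $t>0$,
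\begin{equation}\label{eqdens}
\begin{split}
\Theta^*\leq t\text{ on }Y\ &\Longrightarrow\ \omega(Y)\lesssim t\,\HH^n(Y),\\
\Theta^*\geq t\text{ on }Y\ &\Longrightarrow\ t\,\HH^n(Y)\lesssim\omega(Y).
\end{split}
\end{equation}
The same implications hold with $\Theta_*$ and $\PP^n$ in place of $\Theta^*$ and $\HH^n$, and for any finite measure in place of $\omega$. We also use the differentiation theorem and the weak type $(1,1)$ maximal inequality for Radon measures \cite[Chapter 2]{Ma}. By the former, if $\omega|_Y$ is $n$-rectifiable then $0<\Theta_*=\Theta^*<\infty$ at $\omega$-almost every point of $Y$.

Finally, let $\lambda$ be a measure and $B_0$ a ball. If each point of a set $Z$ is the center of a ball $B\subset B_0$ with $r(B)^n\lesssim\lambda(B)$, then the $5r$-covering theorem gives
\begin{equation}\label{eqcov}
\HH^n_\infty(Z)\lesssim\lambda(B_0).
\end{equation}

\section{The strategy}

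The proof ends with Theorem A and shares a Green function estimate with \cite{AMT}. There, after the scales of high density have been discarded, a Frostman measure is used to bound the Green function by the distance to the good part of the boundary, with no doubling or connectivity. As the gradient of the Green function is essentially the Riesz transform of $\omega$, rectifiability follows from \cite{NToV}. In our situation the high density scales may a priori carry all of the measure, and the task is to show that they do not.

So suppose that $0<\Theta_*<\infty$ on a compact set $E$ with $\omega(E)>0=\HH^n(E)$. Let $u$ be the Green function and $\vp=u/\dist(\cdot,E)$. We work at a scale where the density is bounded and almost all of $\omega$ lies on $E$. The points where the density is high, or where $\omega|_{E^c}$ is noticeable, then form a set of small $\HH^n_\infty$-content, whatever its harmonic measure. Outside this set $\vp$ is bounded above, as in \cite{AMT}. Our key lemma adds that $\vp$ omits some small positive value there. Since most segments miss both $E$ and the bad set, $\vp$ cannot pass from values of order one to values near zero. It follows that $K$ itself has small content, which contradicts thickness.

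If $\omega$ is doubling and $z\in\partial\Omega\setminus E$, the conclusion of Lemma \ref{lemshadow} below is immediate, so NTA domains are an easy case. The difficulty in general comes from parts of the boundary that lie close to $E$ but receive almost no harmonic measure.

Several of our tools have a history in this subject. Touching balls were used for questions about densities by Tolsa \cite{To}. The Alt--Caffarelli--Friedman formula was used to compare the densities of two harmonic measures in \cite{KPT}. Projections were used to find large pieces of the boundary in \cite{DJ} and \cite{Ba}.

The example in Theorem \ref{teo2} alternates two operations. One perforates the boundary and raises the density everywhere. The other wrinkles the boundary and brings the density back down without overshooting. The second operation is the Keldysh--Lavrentiev construction, in the form given by Duren, Shapiro and Shields \cite{DSS}.

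\section{Green functions and Frostman measures}\label{secgreen}

Until the end of Section \ref{secend}, $\Omega$ is as in Theorem \ref{teo1}. Since $\HH^s_\infty\leq(\HH^n_\infty)^{s/n}$ for $s>n$, the set $K$ is $n$-thick in both cases. In case (a) we put $C_0=1$.

A function is {\it admissible} in an open set $V$ if it is continuous, non-negative and subharmonic in $V$ and vanishes on $K\cap V$. We will often use that a continuous non-negative function which is harmonic where it is positive is subharmonic. Fix the pole $p\in\Omega$ of $\omega$ and let $u=G_\Omega(p,\cdot)$. Thickness implies Wiener regularity, so $u$ is admissible in $\R^{n+1}\setminus\{p\}$, and $\Delta u=\omega$ there.

The next lemma is a form of Bourgain's estimate \cite{Bo} and of \cite[Lemmas 4.1 and 4.2]{AMT}.

\begin{lemma}\label{lemfrost}
Let $B=B(z,r)$ with $r\leq r_0$, and let $v$ be admissible near $\overline B$.
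\begin{enumerate}[{\rm(i)}]
\item $\Delta v(\frac12B)\lesssim r^{n-1}\sup_Bv$.
\item If $0<\ve<1$ and $K$ meets $(1-\ve)B$, then $\sup_{\frac12B}v\lesssim_\ve r^{1-n}\Delta v(B)$.
\item If $z\in K$, then $v(q)\lesssim(|q-z|/r)^\alpha\sup_Bv$ for all $q\in B$.
\end{enumerate}
The implicit constants and $\alpha\in(0,1)$ depend only on $n$ and the thickness constant.
\end{lemma}

\begin{proof}
We may assume $r=1$. For (i), integrate $\Delta v$ against a smooth cutoff.

For (ii), take $x\in K\cap(1-\ve)B$. Frostman's lemma gives a measure $\sigma$ on $K\cap\overline B(x,\ve/2)$ with total mass $\gtrsim\ve^n$ and $\sigma(B')\leq r(B')^n$ for all balls $B'$. By this growth condition, its Green potential satisfies $G_B\sigma\leq C_1$, with $C_1=C_1(n)$. Write $v=h-G_B(\Delta v|_B)$, where $h\geq v$ is harmonic in $B$. Since $v=0$ on $\supp\sigma$,
\[
\int h\,d\sigma=\int_BG_B\sigma\,d\Delta v\leq C_1\Delta v(B).
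\]
Harnack's inequality for $h$ now gives (ii).

For (iii), take $\sigma$ as above with $x=z$ and $\ve=1/2$. The maximum principle in $B\setminus\supp\sigma$ gives $v\leq(1-G_B\sigma/C_1)\sup_Bv$. As $G_B\sigma\gtrsim1$ on $\frac12B$, we get $\sup_{\frac12B}v\leq(1-c)\sup_Bv$, and we iterate.
\end{proof}

\begin{lemma}\label{lemacf}
Let $v_1,v_2$ be bounded, continuous, non-negative and subharmonic in $B(x,1/4)$, with $v_1v_2=0$ and $v_1(x)=v_2(x)=0$. Then
\[
\frac{\Delta v_1(B(x,r))}{r^n}\cdot\frac{\Delta v_2(B(x,r))}{r^n}\lesssim\|v_1\|_\infty\|v_2\|_\infty\qquad\text{for $0<r\leq1/16$.}
\]
\end{lemma}

\begin{proof}
Put $J_i(r)=r^{-2}\int_{B(x,r)}|\nabla v_i(q)|^2|q-x|^{1-n}\,dq$. The theorem of Alt, Caffarelli and Friedman (\cite{ACF}, \cite[Chapter 12]{CS}) says that $J_1J_2$ is non-decreasing and that $J_1(1/8)J_2(1/8)\lesssim\|v_1\|_\infty^2\|v_2\|_\infty^2$. By a cutoff and the Cauchy--Schwarz inequality,
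\[
\Delta v_i(B(x,r))\lesssim r^{-1}\int_{B(x,2r)}|\nabla v_i|\lesssim r^nJ_i(2r)^{1/2}.\qedhere
\]
\end{proof}

From here through Lemma \ref{lemshadow}, $E\subset\partial\Omega$ is a non-empty compact set such that, for some $\theta,r_1>0$,
\begin{equation}\label{eqE}
\HH^n(E)=0,\qquad\omega(B(x,r))\geq\theta\,r^n\quad\text{for all $x\in E$, $0<r\leq r_1$.}
\end{equation}
Implicit constants may depend on $n,s,c_0,C_0$ and $\theta$. For $z\notin E\cup\{p\}$ we set $d(z)=\dist(z,E)$ and
\[
\vp(z)=\frac{u(z)}{d(z)},\qquad
a(z)=\frac{\omega(B(z,20d(z)))}{d(z)^n},\qquad
b(z)=\frac{\omega(B(z,20d(z))\setminus E)}{d(z)^n}.
\]

To {\it normalize at $z$} means to replace $u$ by $d^{-1}u(z+d\,\cdot)$ and $\omega$ by $d^{-n}\omega(z+d\,\cdot)$, where $d=d(z)$, and to move $\Omega$, $K$ and $E$ accordingly. We keep the same letters for the new objects. This operation preserves $\vp$, $a$, $b$ and the constants $c_0,C_0,\theta$. We only normalize when $d(z)$ is so small that afterwards $r_0,r_1\geq100$ and $|p|\geq100C_0$.

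After normalizing, $E$ misses $B(0,1)$ and contains a point $y$ with $|y|=1$. By \eqref{eqE} and Lemma \ref{lemfrost}(i),
\begin{equation}\label{eqlow}
\sup_{B(y,r)}u\gtrsim r\qquad\text{for $0<r\leq1$.}
\end{equation}
If $a(z)\leq A$, then Lemma \ref{lemfrost}(ii) in $B(y,18)$ gives $u\lesssim A$ on $B(0,8)$. Applying Lemma \ref{lemfrost}(iii) at a point of $K$ nearest to $q$, we deduce
\begin{equation}\label{eqhol}
u(q)\lesssim A\min(1,\delta(q)^\alpha)\qquad\text{for $q\in B(0,5)$.}
\end{equation}

\section{The key lemma about small values of the Green function}

\begin{lemma}[Key lemma]\label{lemkey}
For each $A\geq1$ there is $\tau\in(0,1)$ with the following property. If $z\notin E$ satisfies $d(z)\leq\tau$, $a(z)\leq A$ and $\vp(z)\leq\tau$, then
\[
b(z)\geq\tau\,\vp(z).
\]
\end{lemma}

The property persists if $\tau$ is decreased.

\begin{proof}
If the lemma fails, there are points $z_j$ with
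\[
d(z_j)\to0,\qquad a(z_j)\leq A,\qquad 0<t_j:=\vp(z_j)\to0,\qquad b(z_j)\leq t_j/j.
\]
Normalize at $z_j$ and call the resulting objects $u_j,\omega_j,K_j,E_j,y_j$. Then $u_j(0)=t_j$ and $\omega_j(B(0,1))\leq t_j/j$. So Lemma \ref{lemfrost}(ii) shows that, for each $\ve>0$,
\begin{equation}\label{eqempty}
K_j\cap B(0,1-\ve)=\varnothing\qquad\text{for all large $j$.}
\end{equation}

\medskip
\noindent{\it Case {\rm(a)}.}
By \eqref{eqhol} and interior gradient estimates, the $u_j$ are bounded and equicontinuous on $\overline B(0,3)$. Along a subsequence they converge uniformly there to a subharmonic function $v\geq0$, and $y_j\to y$. By \eqref{eqempty} and Harnack's inequality, $v=0$ on $\overline B(0,1)$. By \eqref{eqlow},
\begin{equation}\label{eqlowv}
\sup_{B(y,r)}v\gtrsim r\qquad\text{for $0<r\leq1$.}
\end{equation}
Let $h(q)=1-|q|^{1-n}$ if $n\geq2$, and $h(q)=\log|q|$ if $n=1$. This function is harmonic and comparable to $|q|-1$ in the annulus $1<|q|<3$. Set
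\[
D_r=B(y,r)\setminus\overline B(0,1),\qquad m(r)=\sup_{D_r}\frac vh.
\]
The maximum principle in the annulus gives $m(1)<\infty$. We claim that
\begin{equation}\label{eqdecay}
m(r/2)\leq(1-c)\,m(r)\qquad\text{for $0<r\leq1$,}
\end{equation}
with $c>0$ independent of $r$. This contradicts \eqref{eqlowv}, since $\sup_{B(y,r)}v\lesssim m(r)\,r$.

Fix $r$. The points of $B(y_j,r/4)$ within distance $2\kappa r$ of the unit sphere can be covered by $C\kappa^{-n}$ balls of radius $\kappa r$. So they form a set of $s$-content $\lesssim\kappa^{s-n}r^s$. Because $s>n$, we can fix $\kappa\in(0,1/8)$, independent of $r$ and $j$, so that this set does not contain $K_j\cap B(y_j,r/4)$. In view of \eqref{eqempty}, for large $j$ there is
\[
x_j\in K_j\cap B(y_j,r/4)\qquad\text{with}\quad|x_j|\geq1+2\kappa r.
\]
Let $x$ be a limit point of the $x_j$. Applying Lemma \ref{lemfrost}(iii) to $u_j$ in $B(x_j,r/2)$ and passing to the limit, we get
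\[
v(q)\lesssim(|q-x|/r)^\alpha\,m(r)\,r\qquad\text{for $q\in B(x,r/2)$.}
\]
On $B(x,\kappa r)$ we have $h\gtrsim\kappa r$. Hence $v\leq\frac12m(r)h$ on $B(x,\kappa'r)$ for some constant $\kappa'\in(0,\kappa)$.

The function $w=m(r)h-v$ is therefore non-negative and superharmonic in $D_r$, and $w\gtrsim m(r)r$ on $B(x,\kappa'r)$. By the mean value inequality along a chain of boundedly many balls, $w\gtrsim m(r)r$ at all $q\in B(y,3r/4)$ with $|q|\geq1+r/16$. Now let $|\xi|=1$ and $|\xi-y|<r/2$. The ball $B_\xi=B((1+r/8)\xi,r/8)$ lies in $D_r$, and $w\gtrsim m(r)r$ on $\frac12B_\xi$. Comparison with a radial harmonic function in $B_\xi\setminus\frac12\overline B_\xi$ gives $w((1+t)\xi)\gtrsim m(r)t$ for $0<t\leq r/16$. Thus $w\geq c\,m(r)h$ in all of $D_{r/2}$, which is \eqref{eqdecay}.

\medskip
\noindent{\it Case {\rm(b)}.}
We choose three parameters in this order: $\eta>0$ small depending on $A$, then $\rho>0$ small, and then $j$ large. Implicit constants do not depend on $A,\eta,\rho$ or $j$. We omit the index $j$ except in $t_j$, and we write $B_*=B(0,4)$.

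First we cut the origin off from the set $Y=\{q\in B_*:u(q)>\eta\}$. By \eqref{eqhol}, $\delta\geq2\kappa$ on $Y$ for some $\kappa=\kappa(\eta,A)>0$. Let $q_1,\dots,q_N$ be a maximal $\kappa$-separated subset of $Y$, so that $N\leq N(\eta,A)$.

Suppose that $q_i$ can be joined to $0$ inside $\Omega\cap B_*$. Then the path $\gamma$ from $0$ to $q_i$ given by \eqref{eqsep} has diameter at most $8C_0$. If $\delta>\rho$ on all of $\gamma$, Harnack's inequality gives $\eta<u(q_i)\leq C(\rho)t_j$, which is false for large $j$. So there is $w_i\in\gamma$ with $\delta(w_i)\leq\rho$, and the ball $B_i=\overline B(w_i,C_0\rho)$ meets every path in $\Omega$ from $0$ to $q_i$. Let $X$ be the union of these balls.

On $3B_i$ we have $\delta\leq4C_0\rho$. We take $\rho$ so small that $4C_0\rho<\min(\kappa,1/100)$ and, by \eqref{eqhol}, $u\leq\eta$ on $X\cap B_*$. By \eqref{eqempty} we may assume that $K$ misses $B(0,15/16)$. Let $U$ be the component of $B_*\setminus(K\cup X)$ that contains $B(0,7/8)$, and let $W$ be the union of the other components. We claim that
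\begin{equation}\label{eqU}
u\leq\eta\qquad\text{on $B_*\setminus W$.}
\end{equation}
Otherwise there is $q\in U\cap Y$, and $|q-q_i|\leq\kappa$ for some $i$. On the segment $[q,q_i]$ we have $\delta\geq\kappa$, so this segment misses $K\cup X$. Hence $q_i\in U$, which contradicts the choice of $B_i$.

Next we define two functions with disjoint positivity sets. The open sets $U$ and $W$ are Wiener regular, as their complements are thick at each boundary point. Let $v$ solve the Dirichlet problem in $W$ with data $(u-\eta)^+$, and set $v=0$ on $B_*\setminus W$. The data vanish on $\partial W\cap B_*\subset K\cup X$, so $v$ is admissible in $B_*$. By the maximum principle and \eqref{eqU},
\begin{equation}\label{equv}
0\leq u-v\leq\eta\qquad\text{in $B_*$.}
\end{equation}
Let $g=G_U(0,\cdot)$, and let $\nu$ be the harmonic measure of $U$ with pole $0$. Away from the origin, $g$ is admissible and $\Delta g=\nu$. Moreover $gv=0$, and $g\leq G_{B_*}(0,\cdot)\lesssim1$ outside $B(0,1/8)$.

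If $B_i$ meets $B(0,3)$, then $v+g\lesssim A\rho^\alpha$ on $3B_i$, by \eqref{eqhol} for $v$ and by Lemma \ref{lemfrost}(iii) for $g$. So Lemma \ref{lemfrost}(i) gives, for $\rho$ small enough,
\begin{equation}\label{eqX}
(\Delta v+\nu)(X\cap B(0,3))\leq CNA\rho^\alpha\leq\eta.
\end{equation}

Let $\lambda$ be the restriction of $(\omega-\Delta v)^+$ to $B(0,2)$. In $B_*\setminus X$ the function $u-v$ is non-negative, harmonic off $K$ and zero on $K$, hence subharmonic. Thus $(\omega-\Delta v)^-\leq\Delta v|_X$. Take a smooth $\chi$ with $1_{B(0,2)}\leq\chi\leq1_{B(0,3)}$. By \eqref{equv} and \eqref{eqX},
\begin{equation}\label{eqlam}
\|\lambda\|\leq\int(u-v)\,\Delta\chi+\Delta v(X\cap B(0,3))\lesssim\eta.
\end{equation}

We now show that $\nu$ charges $E$. Since $B(0,7/8)\subset U$, we have $g(13y/16)\gtrsim1$. So $\nu(B(y,1/2))\gtrsim1$ by Lemma \ref{lemfrost}(ii). On $\partial B(0,1/4)$ we have $g\lesssim1$ and $u\gtrsim t_j$. By the maximum principle, $Cu/t_j-g\geq0$ in $B_*\setminus B(0,1/4)$. In $B(y,1/2)\setminus X$ this function is harmonic off $K$ and zero on $K$, hence subharmonic. That is, $\nu\leq C\omega/t_j$ there, and so
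\[
\nu\bigl(B(y,1/2)\setminus(X\cup E)\bigr)\lesssim b(z_j)/t_j\leq1/j.
\]
Together with \eqref{eqX}, for $\eta$ small and $j$ large this yields
\begin{equation}\label{eqnuE}
\nu(E\cap B(y,1/2))\gtrsim1.
\end{equation}

Since $\HH^n(E)=0$, \eqref{eqdens} shows that $\nu$ has infinite upper density at $\nu$-almost every point of $E$. By \eqref{eqlam}, \eqref{eqnuE} and the maximal inequality, we can choose such a point $x\in E\cap B(y,1/2)$ which also satisfies
\[
\lambda(B(x,r))\lesssim\eta\,\nu(B(x,r))\qquad\text{for all $r>0$.}
\]
Put $D(r)=r^{-n}\nu(B(x,r))$. On $B(0,2)$ we have $\omega\leq\Delta v+\lambda$. So \eqref{eqE} and Lemma \ref{lemacf}, applied to $v$ and $g$, give
\begin{equation}\label{eqfin}
\theta\leq\frac{\omega(B(x,r))}{r^n}\lesssim\frac A{D(r)}+\eta\,D(r)\qquad\text{for $0<r\leq1/16$.}
\end{equation}
We have $D(1/16)\leq16^n<\eta^{-1/2}$ and $D(r/2)\leq2^nD(r)$, while $D(2^{-k})$ is unbounded. Hence some $r\leq1/16$ satisfies $\eta^{-1/2}\leq D(r)\leq2^n\eta^{-1/2}$. For this $r$, \eqref{eqfin} reads $\theta\lesssim A\eta^{1/2}$, which is false if $\eta$ is small enough.
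\end{proof}

\section{The end of the proof of Theorem \ref{teo1}}\label{secend}

The key lemma implies that every point of $K\setminus E$ near $E$ is bad in one of two ways.

\begin{lemma}\label{lemshadow}
For each $A\geq1$ there is $\ve>0$ such that every $z\in K\setminus E$ with $d(z)\leq\ve$ satisfies
\[
\omega(B(z,100d(z)))>A\,d(z)^n\qquad\text{or}\qquad\omega(B(z,100d(z))\setminus E)>\ve\,d(z)^n.
\]
\end{lemma}

\begin{proof}
Suppose that both inequalities fail, and normalize at $z$. As $0\in K$ and $\omega(B(0,1))\leq\ve$, Lemma \ref{lemfrost}(ii) gives $u\lesssim\ve$ on $B(0,1/2)$. By \eqref{eqlow}, there is $q\in B(y,1)$ with $u(q)\gtrsim1$; in particular $q\neq0$. By \eqref{eqhol} and Harnack's inequality, $u\geq c_1$ on $B(q,\rho)$, for some $c_1\gtrsim1$ and some $\rho=\rho(A)\in(0,1/4)$. Consider the parallel segments
\[
I_e=[e,q+e]\subset B(0,3),\qquad e\perp q,\quad|e|<\rho.
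\]

Let $A'$ be a large constant, and let $\tau\leq c_1/4$ be given by Lemma \ref{lemkey} for $A'$. Set
\[
Z=\{w\in B(0,3)\setminus E:\ a(w)>A'\text{ or }b(w)\geq\tau^2\}.
\]
For $w\in B(0,3)$ we have $d(w)\leq4$, so $B(w,20d(w))\subset B(0,100)$. From \eqref{eqcov} with $\lambda=\omega/A'+\tau^{-2}\omega|_{E^c}$, and from $\HH^n(E)=0$, we get
\[
\HH^n_\infty(Z\cup E)\lesssim\frac A{A'}+\frac\ve{\tau^2}.
\]
We choose first $A'$ and then $\ve$ so that the right side is much smaller than $\rho^n$. Then the orthogonal projection of $Z\cup E$ onto $q^\perp$ does not cover the disc $\{|e|<\rho\}$, so some $I_e$ misses $Z\cup E$.

On this segment $\vp$ is continuous. At one end $\vp(e)\leq C\ve<\tau$, if $\ve$ is small, and at the other $\vp(q+e)\geq c_1/4\geq\tau$. So $\vp(w)=\tau$ for some $w\in I_e$. We have $a(w)\leq A'$, and in the original scale $d(w)\leq4\ve\leq\tau$. Lemma \ref{lemkey} gives $b(w)\geq\tau^2$, contradicting $w\notin Z$.
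\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Let $F=\{0<\Theta_*<\infty\}$ and $F_\infty=F\cap\{\Theta^*=\infty\}$. By \eqref{eqdens}, $\HH^n(F_\infty)=0$. Suppose that $\omega(F_\infty)>0$. Then $F_\infty$ contains a compact set $E$ with $\omega(E)>0$ which satisfies \eqref{eqE} for some $\theta,r_1$. Let $x_0\in E$ be a point of $\omega$-density of $E$. Since $\Theta_*(x_0)<\infty$, there are $M<\infty$ and radii $R_j\to0$ such that
\[
\omega(B(x_0,R_j))\leq MR_j^n,\qquad\omega(B(x_0,R_j)\setminus E)=o(R_j^n).
\]
Given $A$, take $\ve$ from Lemma \ref{lemshadow}. For large $j$, that lemma applies to every $z\in K\cap B(x_0,R_j/101)\setminus E$, and $B(z,100d(z))\subset B(x_0,R_j)$. We apply \eqref{eqcov} with $\lambda=\omega/A+\ve^{-1}\omega|_{E^c}$. Since $K$ is $n$-thick and $\HH^n(E)=0$,
\[
R_j^n\lesssim\HH^n_\infty\bigl(K\cap B(x_0,R_j/101)\bigr)\lesssim\frac MA\,R_j^n+\frac{o(R_j^n)}\ve.
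\]
The implicit constants do not depend on $A$. Letting $j\to\infty$ and then $A\to\infty$, we reach a contradiction.

So $0<\Theta^*<\infty$ at $\omega$-almost every point of $F$. By \eqref{eqdens}, the set $\{0<\Theta^*<\infty\}$ has $\sigma$-finite $\HH^n$-measure, and $\omega\ll\HH^n$ on it. By Theorem A, $\omega$ is $n$-rectifiable on this set, and hence on $F$.
\end{proof}

\begin{proof}[Proof of the corollaries]
We have just seen that $\omega$ is $n$-rectifiable on the set where at least one of the two densities is positive and finite. Almost every point of this set belongs to $R$, which gives Corollary \ref{coro1}.

In Corollary \ref{coro2}, the packing version of \eqref{eqdens} gives $\omega(E\cap\{\Theta_*=0\})=0$ and $\PP^n(\{\Theta_*=\infty\})=0$. As $\omega|_E\ll\PP^n$, almost every point of $E$ lies in $F$.
\end{proof}

\section{Sieves and wrinkles}

We turn to Theorem \ref{teo2}, starting in the plane. We will use two kinds of {\it patterns}. Each is a closed set $P\subset\C$ with $P+1=P$, whose boundary is analytic and lies in a horizontal strip. Each comes with a continuous function $g_P$ which is harmonic off $P$ and zero on $P$, and such that $g_P(\zeta)-(\im\zeta)^+$ is bounded.

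\medskip
\noindent{\it The sieve.} Let
\[
P=\{\zeta:|e^{-2\pi i\zeta}-1|\leq1/3\},\qquad g_P(\zeta)=\frac1{2\pi}\log^+\bigl(3|e^{-2\pi i\zeta}-1|\bigr).
\]
Then $P=O+\mathbb Z$, where $O$ is a closed Jordan domain with $B(0,1/25)\subset O\subset B(0,1/15)$. A direct computation gives
\begin{equation}\label{eqsieve}
2\leq|\nabla g_P|\leq4\quad\text{on $\partial O$},\qquad\int_{\partial O}|\nabla g_P|\,d\HH^1=1.
\end{equation}

\medskip
\noindent{\it The wrinkles.} These come from the next lemma, which is essentially contained in \cite{DSS}.

\begin{lemma}\label{lemwr}
Given $\Lambda>1$ and $\eta>0$, there is a function $f$, univalent in a neighborhood of $\{\im\zeta\geq0\}$, such that $f(\zeta)-\zeta$ is bounded and $1$-periodic, $|f'|\leq\Lambda$, and
\[
\bigl|\{t\in[0,1]:|f'(t)|\geq0.9\Lambda\}\bigr|\geq1-\eta.
\]
\end{lemma}

\begin{proof}
By \cite{Pi} or \cite{Ka}, there is a singular probability measure on the circle whose primitive belongs to the little Zygmund class. Its Herglotz transform then lies in the little Bloch space (see \cite[Chapter 7]{Po}). Composing with $e^{2\pi i\zeta}$, we get a $1$-periodic holomorphic function $H$ in the upper half-plane with $\re H>0$ and $H(i\infty)=1$ such that, as $y\to0$,
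\[
\re H(t+iy)\to0\quad\text{for a.e.\ $t$},\qquad\sup_t\,y|H'(t+iy)|\to0.
\]
The function $H_M(\zeta)=M^{-1}\sum_{l=0}^{M-1}H((\zeta+l)/M)$ has the same properties. For $y\leq1$,
\[
y|H_M'(t+iy)|\leq\ve_M:=\sup_{\im\zeta\leq1/M}\im\zeta\,|H'(\zeta)|.
\]
The same bound holds for $y\geq1$, by Schwarz's lemma in the variable $e^{2\pi i\zeta}$. Note that $\ve_M\to0$.

Define $f_0$ by $f_0'=\exp((1-H_M)\log\Lambda)$. Then $y|f_0''/f_0'|\leq\ve_M\log\Lambda$. By Cauchy's estimates, for large $M$ the Schwarzian derivative of $f_0$ has modulus at most $1/(2y^2)$. So $f_0$ is univalent, by Nehari's criterion. Also $|f_0'|\leq\Lambda$, and $|f_0'(t+iy)|\to\Lambda$ as $y\to0$ for almost every $t$. Finally, $f_0'-1$ is periodic and decays exponentially at $i\infty$. Thus $f(\zeta)=f_0(\zeta+iy_0)$ has the required properties when $y_0>0$ is small.
\end{proof}

The {\it wrinkle} with parameters $\Lambda,\eta$ is the closed region $P=\C\setminus f(\{\im\zeta>0\})$ below the curve $f(\R)$, with $g_P=\im f^{-1}$ off $P$. Thus
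\begin{equation}\label{eqwr}
|\nabla g_P(f(t))|=1/|f'(t)|\qquad\text{for $t\in\R$.}
\end{equation}

By a {\it configuration} we mean a finite union $L$ of disjoint closed Jordan domains with analytic boundaries. Let $g$ be the Green function of $\C\setminus L$ with pole at infinity, so that $g=0$ on $L$ and $g(z)=\frac1{2\pi}\log|z|+O(1)$ at infinity. The harmonic measure $\Delta g$ has a continuous positive density $k=|\nabla g|$ with respect to arc length on $\partial L$.

Let $D$ be a component of $L$, with harmonic measure $m$. The harmonic conjugate of $g$ has period $m$ around $D$. So, by reflection, for small $h>0$ there is an $m$-periodic holomorphic map $\psi$, defined near the strip $S=\{|\im\zeta|\leq h\}$ and injective modulo $m$, such that
\[
\psi(\R)=\partial D,\qquad g(\psi(\zeta))=(\im\zeta)^+.
\]
On $\R$ we have $|\psi'|=1/k\circ\psi$, so $\psi$ carries length on $[0,m)$ to harmonic measure on $\partial D$. The closed domain bounded by $\psi(\R-ih)$ is the {\it core} of $D$.

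To {\it insert a pattern $P$ in $D$} means to replace $D$ by the union of its core and $\psi(S\cap\ve P)$, where $\ve=m/N$ and $N$ is a large integer. A wrinkle turns $D$ into another Jordan domain. A sieve turns it into its core together with $N$ {\it ovals} $\psi(\ve(O+l))$.

\begin{lemma}\label{lemins}
Fix some components of $L$, and for each of them a pattern and a small $h$. Let $L_N$ be the configuration obtained by inserting these patterns, with Green function $g_N$ and density $k_N$. Then $\|g_N-g\|_\infty=O(1/N)$, and for each modified component
\[
k_N(\psi(\ve\zeta))\,|\psi'(\ve\zeta)|\longrightarrow|\nabla g_P(\zeta)|\qquad\text{as $N\to\infty$, uniformly in $\zeta\in\partial P$.}
\]
\end{lemma}

\begin{proof}
The function $g-g_N$ is continuous on the Riemann sphere and subharmonic off $\partial L_N$. On $\partial L_N$ it is $O(1/N)$. Hence $g-g_N\leq C/N$.

Similarly, $g_N-g$ attains its maximum $M$ on $\partial L$. If $M>0$, this happens on a modified component, at a point $\psi(t)$ with $t\in\R$. For a suitable $C$ depending on $P$, the set $\ve P$ fills a fixed proportion $c$ of the disc $B(t,C\ve)$. In this disc $g_N\circ\psi$ is subharmonic and at most $M+C\ve$. The mean value inequality gives $M\leq(1-c)(M+C\ve)$, so $M=O(1/N)$.

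Given any integers $l_N$, put $v_N(\zeta)=\ve^{-1}g_N(\psi(\ve(\zeta+l_N)))$ for $|\im\zeta|<h/\ve$. These functions are harmonic off $P$ and zero on $P$, and $|v_N-(\im\zeta)^+|\leq C$. By reflection across $\partial P$, every subsequence has a further subsequence converging locally in $C^1$ up to $\partial P$. The limit differs from $g_P$ by a bounded harmonic function in $\C\setminus P$ which vanishes on $\partial P$. In the plane such a function is zero. So $\nabla v_N\to\nabla g_P$ locally uniformly on $\partial P$. As the $l_N$ were arbitrary, the lemma follows.
\end{proof}

\section{The proof of Theorem \ref{teo2}}

We construct configurations $L_j$, with Green functions $g_j$, harmonic measures $\omega_j$ and densities $k_j$. Some ovals of $L_j$ are {\it active}. All other components are never modified again. Each oval $Q$ has a center $z_Q$ and a size $\ell_Q$, and in the generation $j$ in which it is created it satisfies
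\begin{equation}\label{eqind}
B(z_Q,\ell_Q/30)\subset Q\subset B(z_Q,\ell_Q/14),\qquad
\min_{\partial Q}k_j\geq\frac32,\qquad\max_{\partial Q}k_j\leq3\min_{\partial Q}k_j.
\end{equation}
We write $B_Q=\overline B(z_Q,\ell_Q/12)$. Let $L_0$ be a closed disc of radius $1/(4\pi)$, so that $k_0=2$. We regard it as an active oval whose size is $20$ times its radius.

Suppose that $L_j$ has been built, and let $\eta_j=2^{-j-3}$. First, in each active oval $D$ we insert a wrinkle with parameters $\Lambda=\frac45\min_{\partial D}k_j>1$ and $\eta_j$. Call the new component $D'$, and the new harmonic measure and density $\omega'$ and $k'$. On $\partial D$ we have $\frac54\Lambda\leq k_j\leq\frac{15}4\Lambda$. By Lemma \ref{lemins} and \eqref{eqwr}, at the point $\psi(\ve f(t))\in\partial D'$,
\[
k'=(1+o(1))\,\frac{k_j(\psi(\ve t))}{|f'(t)|},\qquad d\omega'=(1+o(1))\,\ve\,dt.
\]
So for large $N$,
\begin{equation}\label{eqstep}
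k'\geq1\ \text{ on $\partial D'$},\qquad\omega'(\partial D'\cap\{k'\leq5\})\geq(1-2\eta_j)\,\omega_j(D),
\end{equation}
and $B(z_D,\ell_D/35)\subset D'\subset B(z_D,\ell_D/13)$.

Second, with this configuration fixed, we insert a sieve in each $D'$. We take $h$ so small that the core of $D'$ contains $B(z_D,\ell_D/40)$. The result is $L_{j+1}$. With $\psi$ and $\ve$ now referring to $D'$, the {\it children} of $D$ are the ovals $Q_l=\psi(\ve(O+l))$, $l\in\mathbb Z/N\mathbb Z$, with centers and sizes
\[
z_l=\psi(\ve l),\qquad\ell_l=\ve|\psi'(\ve l)|=\ve/k'(z_l).
\]
We declare $Q_l$ active if $k'(z_l)\leq6$. By Lemma \ref{lemins} and \eqref{eqsieve}, for large $N$ we have $1.9\,k'(z_l)\leq k_{j+1}\leq4.1\,k'(z_l)$ on $\partial Q_l$, and $\omega_{j+1}(Q_l)=(1+o(1))\ve$. The centers lie on a fixed smooth Jordan curve, with $|z_{l+1}-z_l|=(1+o(1))\ell_l$. Hence, for large $N$, the children satisfy \eqref{eqind} and have the following properties.
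\begin{enumerate}
\item The discs $B(z_l,\ell_l/3)$ are pairwise disjoint and contained in $B_D$, and each meets $L_{j+1}$ only in $Q_l$.
\item We have $|z_{l+1}-z_l|\leq2\ell_l$ and $\ell_l\leq\ell_D/100$, and the set of centers has diameter greater than $\ell_D/25$.
\item We have $\omega_{j+1}(Q_l)\geq\ell_l/2$, and $\omega_{j+1}(Q_l)\leq7\ell_l$ if $Q_l$ is active.
\item The active children have total $\omega_{j+1}$-measure at least $(1-3\eta_j)\,\omega_j(D)$.
\end{enumerate}
The last two use \eqref{eqstep} and the continuity of $k'$.

By (1), if $Q$ is an oval of generation $i\leq j$, then $L_j\cap B(z_Q,\ell_Q/3)\subset B_Q$. So $\omega_j(B_Q)=\int g_j\,\Delta\chi_Q$ for a fixed cutoff $\chi_Q$. By Lemma \ref{lemins} we may therefore also require
\begin{equation}\label{eqsmall}
\|g_{j+1}-g_j\|_\infty\leq2^{-j},\qquad|\omega_{j+1}(B_Q)-\omega_j(B_Q)|\leq2^{-j-2}\omega_i(Q)
\end{equation}
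for all such $Q$. This completes the induction.

Let $E_j$ be the union of the discs $B_Q$ over the active ovals of generation $j$, and set
\[
E=\bigcap_jE_j,\qquad K=\bigcap_j(L_j\cup E_j),\qquad\Omega=\C\setminus K.
\]
Both intersections are decreasing. Each $L_j\cup E_j$ is a finite union of disjoint closed Jordan domains, so $\Omega$ is a domain. The set $K$ is the union of $E$, the cores and the inactive ovals. The uniform limit $g=\lim g_j$ is harmonic in $\Omega$ and vanishes on the cores and the inactive ovals. It also vanishes on $E$, which lies in the closure of the union of the cores. So $g$ is the Green function of $\Omega$ with pole at infinity, and $\omega=\Delta g$ is the corresponding harmonic measure. By Harnack's inequality, any other pole gives a comparable measure.

From (3) and \eqref{eqsmall},
\begin{equation}\label{eqmass}
\omega(B_Q)\geq\ell_Q/4\ \text{ for all ovals $Q$},\qquad\omega(B_Q)\leq14\ell_Q\ \text{ for active $Q$.}
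\end{equation}
From (4) and \eqref{eqsmall}, $\omega(E)\geq\frac12\prod_j(1-3\eta_j)>0$.

\begin{lemma}\label{lemchain}
If $Q$ is a child of $D$, $x\in B_Q$ and $\ell_Q\leq r\leq\ell_D$, then, with absolute constants,
\[
\omega(B(x,r))\gtrsim r\qquad\text{and}\qquad\HH^1_\infty(K\cap B(x,r))\gtrsim r.
\]
\end{lemma}

\begin{proof}
By monotonicity in $r$, we may assume $r\leq\ell_D/100$. Consider the children $Q_l$ of $D$ with $d_l:=|z_l-x|<r/2$. One of them is $Q$. The others satisfy $\ell_l\leq3d_l$, by (1). So all the corresponding discs $B_{Q_l}$ lie in $B(x,r)$.

Start at $Q$ and move through consecutive children. By (2), we eventually leave $B(x,r/2)$, and each step has length at most $2\ell_l$. So the intervals $[d_l-2\ell_l,d_l+2\ell_l]$ with $d_l<r/2$ cover $[0,r/2)$. Choose a disjoint subfamily with $\sum\ell_l\gtrsim r$. The first estimate now follows from \eqref{eqmass}.

Each disc $B(z_l,\ell_l/40)$ lies in a core or in an inactive oval, hence in $K$. So the $1$-Lipschitz map $z\mapsto|z-x|$ sends $K\cap B(x,r)$ onto a set that contains the intervals $[d_l,d_l+\ell_l/40)$. Those from the subfamily are disjoint, and the second estimate follows.
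\end{proof}

For $x\in E$, the ranges of $r$ in Lemma \ref{lemchain} cover $(0,\ell_{L_0}]$. Any other $x\in K$ lies, for some oval $Q$, in a continuum in $K\cap B_Q$ of diameter at least $\ell_Q/20$, namely an inactive oval or a core. This gives $\HH^1_\infty(K\cap B(x,r))\gtrsim r$ for $r\leq\ell_Q$, and the lemma takes care of $\ell_Q\leq r\leq\ell_{L_0}$. Thus $K$ is $1$-thick, and $\Theta_*\gtrsim1$ on $E$.

If $x\in E\cap B_Q$ and $Q$ is active, then
\begin{equation}\label{eqgap}
K\cap B(x,\ell_Q/4)\subset B_Q\subset\overline B(x,\ell_Q/6).
\end{equation}
With \eqref{eqmass} this gives $\Theta_*\leq56$ on $E$. By the packing version of \eqref{eqdens}, $\omega|_E$ is comparable to $\PP^1|_E$.

Let $\Gamma$ be a Lipschitz graph. By \eqref{eqgap}, no point of $E\cap\Gamma$ is a point of density of $E$ for $\HH^1|_\Gamma$, so $\HH^1(E\cap\Gamma)=0$. Hausdorff and packing measures are comparable on a Lipschitz graph, so $\omega(E\cap\Gamma)=0$. By Theorem A and \eqref{eqdens}, the set $E\cap\{\Theta^*<\infty\}$ then has $\omega$-measure zero, and hence also $\HH^1$-measure zero. Since $\HH^1(\{\Theta^*=\infty\})=0$, we conclude that $\HH^1(E)=0$. This proves the theorem for $n=1$.

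For $n\geq2$, take $\widetilde\Omega=\Omega\times\R^{n-1}$ and $\widetilde E=E\times\R^{n-1}$. Then $\HH^n(\widetilde E)=0$. Products of Frostman measures on $K$ with Lebesgue measure show that the complement of $\widetilde\Omega$ is $n$-thick. Brownian motion leaves $\widetilde\Omega$ when its first two coordinates leave $\Omega$, which happens at a positive finite time. Conditionally on the path of these two coordinates, the remaining coordinates of the exit point have a non-degenerate Gaussian law. So the harmonic measure $\widetilde\omega$ of $\widetilde\Omega$ and the product $\mu=\omega\times\mathcal L^{n-1}$ are mutually absolutely continuous. In particular $\widetilde\omega(\widetilde E)>0$. We have
\[
r^{n-1}\omega(B(x,r/2))\lesssim\mu\bigl(B((x,x'),r)\bigr)\lesssim r^{n-1}\omega(B(x,r)),
\]
so the lower $n$-density of $\mu$ lies between two positive constants on $\widetilde E$. By the differentiation theorem, that of $\widetilde\omega$ is positive and finite almost everywhere on $\widetilde E$. Finally, for an $n$-dimensional Lipschitz graph $\Gamma$,
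\[
\mu(\widetilde E\cap\Gamma)\lesssim\PP^n(\widetilde E\cap\Gamma)\lesssim_\Gamma\HH^n(\widetilde E\cap\Gamma)=0,
\]
and so $\widetilde\omega(\widetilde E\cap\Gamma)=0$.\qed

\begin{thebibliography}{NToV}

\bibitem[ACF]{ACF} H.~W. Alt, L.~A. Caffarelli and A.~Friedman, {\it Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984), 431--461.

\bibitem[AHM+]{AHM} J.~Azzam, S.~Hofmann, J.~M. Martell, S.~Mayboroda, M.~Mourgoglou, X.~Tolsa and A.~Volberg, {\it Rectifiability of harmonic measure}, Geom. Funct. Anal. 26 (2016), 703--728.

\bibitem[AMT]{AMT} J.~Azzam, M.~Mourgoglou and X.~Tolsa, {\it Rectifiability of harmonic measure in domains with porous boundaries}, arXiv preprint, May 2015.

\bibitem[Ba]{Ba} M.~Badger, {\it Null sets of harmonic measure on NTA domains: Lipschitz approximation revisited}, Math. Z. 270 (2012), 241--262.

\bibitem[Bi]{Bi} C.~J. Bishop, {\it Some questions concerning harmonic measure}, in Partial Differential Equations with Minimal Smoothness and Applications, IMA Vol. Math. Appl. 42, Springer, 1992, 89--97.

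\bibitem[BHK]{BHK} M.~Bonk, J.~Heinonen and P.~Koskela, {\it Uniformizing Gromov hyperbolic spaces}, Ast\'erisque 270 (2001).

\bibitem[Bo]{Bo} J.~Bourgain, {\it On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987), 477--483.

\bibitem[CS]{CS} L.~Caffarelli and S.~Salsa, {\it A Geometric Approach to Free Boundary Problems}, Amer. Math. Soc., 2005.

\bibitem[Ch]{Ch} S.~Choi, {\it The lower density conjecture for harmonic measure}, J. Anal. Math. 93 (2004), 237--269.

\bibitem[DJ]{DJ} G.~David and D.~Jerison, {\it Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals}, Indiana Univ. Math. J. 39 (1990), 831--845.

\bibitem[DSS]{DSS} P.~L. Duren, H.~S. Shapiro and A.~L. Shields, {\it Singular measures and domains not of Smirnov type}, Duke Math. J. 33 (1966), 247--254.

\bibitem[Fa]{Fa} K.~Falconer, {\it Techniques in Fractal Geometry}, Wiley, 1997.

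\bibitem[GM]{GM} J.~B. Garnett and D.~E. Marshall, {\it Harmonic Measure}, Cambridge Univ. Press, 2005.

\bibitem[Ka]{Ka} J.-P. Kahane, {\it Trois notes sur les ensembles parfaits lin\'eaires}, Enseign. Math. 15 (1969), 185--192.

\bibitem[KPT]{KPT} C.~Kenig, D.~Preiss and T.~Toro, {\it Boundary structure and size in terms of interior and exterior harmonic measures in higher dimensions}, J. Amer. Math. Soc. 22 (2009), 771--796.

\bibitem[LT]{LT} L.~Lloret and X.~Tolsa, {\it Failure of almost monotonicity of harmonic measure density ratios at points of vanishing codimension-one density}, arXiv:2608.17838.

\bibitem[Ma]{Ma} P.~Mattila, {\it Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.

\bibitem[NToV]{NToV} F.~Nazarov, X.~Tolsa and A.~Volberg, {\it The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014), 517--532.

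\bibitem[Pi]{Pi} G.~Piranian, {\it Two monotonic, singular, uniformly almost smooth functions}, Duke Math. J. 33 (1966), 255--262.

\bibitem[Po]{Po} Ch.~Pommerenke, {\it Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem[To]{To} X.~Tolsa, {\it The mutual singularity of harmonic measure and Hausdorff measure of codimension smaller than one}, Int. Math. Res. Not. IMRN (2021).

\bibitem[Wo]{Wo} T.~H. Wolff, {\it Counterexamples with harmonic gradients in $\R^3$}, in Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton Univ. Press, 1995, 321--384.

\end{thebibliography}

\end{document}
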